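\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ra}{\mathfrak{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks

\begin{flushleft}
{\Large {\bf The limit of ranges of the Landau--Coulomb flow and a Liouville theorem for bounded ancient solutions}}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent {\bf Abstract}. Bounded smooth solutions of the spatially homogeneous Landau equation with Coulomb interaction are studied under the sole integrability condition that gives a meaning to the coefficients. Mass, energy, and entropy may be infinite. The ranges of the evolution over times $1,2,\ldots$ form a nested sequence, and its limit is shown to be the class of Maxwellians. Consequently every bounded ancient solution is a stationary Maxwellian, as conjectured by Silvestre. The proof derives a property of a single range from a localized Fisher information inequality and carries it to all scales by the mappings that commute with the flow.

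\medskip
\noindent {\small {\it Short title}. Ancient solutions of the Landau--Coulomb equation}

\section{Introduction}

For $v,v_*\in\R^3$ let $z=v-v_*$, $r=|z|$, and $\Pi=I-r^{-2}z\otimes z$. A star attached to a function means its value at $v_*$. For a bounded function $f\geq0$ on $\R^3$ let
\[
A[f]=\int r^{-1}\Pi f_*\,dv_*,\qquad a[f]=\int r^{-1}f_*\,dv_*,\qquad
N(f)=\int\min(1,|v|^{-1})f\,dv.
\]
The function $a[f]=\frac12\operatorname{tr}A[f]$ is finite exactly when $N(f)<\infty$. The Landau--Coulomb equation is
\begin{equation}\label{LC}
\partial_tf=\dv\big(A[f]\nabla f-2f\nabla a[f]\big)=A[f]:D^2f+8\pi f^2.
\end{equation}
By a \emph{solution} on an interval $J$ we mean a bounded nonnegative $C^\infty$ function $f_t(v)$ on $J\times\R^3$ that satisfies \eqref{LC} and has $N(f_t)$ bounded on compact subintervals of $J$. It is \emph{ancient} if $J=(-\infty,0]$. The \emph{Maxwellians} $ce^{-b|v-u|^2}$, with $c\geq0$, $b>0$, and $u\in\R^3$, are stationary solutions.

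Let $\Ra(t,K)$ be the class of terminal values $f_0$ of solutions on $(-t,0]$ satisfying $f\leq K$. It is the range of the evolution over time $t$ under the bound $K$; uniqueness of solutions is not needed for this definition. We have $\Ra(1,K)\supset\Ra(2,K)\supset\cdots$, and we put
\[
\Ra_\infty(K)=\bigcap_{n=1}^\infty\Ra(n,K).
\]

In connection with blow-up analysis, Silvestre (2022, Conjecture 7.5) conjectured that a bounded smooth ancient solution of \eqref{LC} with well-defined coefficients must be a stationary Maxwellian. The difficulty is that $N(f)<\infty$ permits tails such as $|v|^{-3-\beta}$ for every $\beta>-1$, so that neither the conservation laws nor the $H$-theorem are available. We prove the conjecture in the following form.

\begin{thm}\label{main}
{\rm(i)} For every $K>0$, $\Ra_\infty(K)$ is the class of Maxwellians bounded by $K$.

{\rm(ii)} Every ancient solution of \eqref{LC} is a Maxwellian independent of time.
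\end{thm}

The formulation of (i) follows Sato (2011), who found the limits of the ranges of iterated stochastic integral mappings. He bounds such a limit from above by taking a property of one range and transporting it with commuting mappings. The radial power laws $s^{-\beta-1}ds$ of small index $\beta$ are then eliminated by their behavior at infinity. Since \eqref{LC} is nonlinear, his lemmas do not apply, but part of our proof has a similar outline. The counterparts of his dilations and convolution powers are $T_R\varphi(v)=\varphi(Rv)$ and $P_c\varphi=c\varphi$. If $f_t(v)$ is a solution, so is $cf_{ct}(Rv)$. Hence
\begin{equation}\label{comm}
P_cT_R\,\Ra(t,K)=\Ra(t/c,cK),\qquad P_cT_R\,\Ra_\infty(K)\subset\Ra(1,cK)
\end{equation}
for all $c,R>0$. We show that a nondegenerate member of $\Ra(1,K)$ has mass $O(s^2)$ in the ball of radius $s$, with a constant depending only logarithmically on $K$. By \eqref{comm} this holds at every scale for members of the limit class. It excludes the indices $-1<\beta\leq0$ and forces finite mass and entropy. A comparison of entropy with truncated energy then identifies the limit.

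Section 2 reviews earlier work and states the results that we quote. Section 3 contains the proof. Examples are given in Section 4 and remaining questions in Section 5.

\section{Known results}

The analogous question for finite energy solutions of the Boltzmann equation was raised in Villani (2002, Chapter 1, Section 2.9). For Maxwell molecules, Bobylev and Cercignani (2002) answered it when all moments are finite, and constructed non-stationary eternal solutions of infinite energy. Lu and Mouhot (2015) answered it for hard potentials with angular cutoff. They used a relaxation rate that depends only on the conserved quantities. For \eqref{LC}, the relaxation estimates of Carrapatoso et al.\ (2017) depend on the entropy and on higher moments of the initial value, so they do not apply to an ancient solution as it stands.

Guillen and Silvestre (2025) proved that the Fisher information decreases along rapidly decaying solutions of \eqref{LC}, and deduced that such solutions do not blow up. They lifted the equation to $f\otimes f$ and used the following inequality.

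\begin{prop}\label{GS}
Let $F$ be a smooth positive even function on the unit sphere $S^2$. Let $u=\log F$ and $\Gamma_2(u)=|\nabla_\sigma^2u|^2+|\nabla_\sigma u|^2$, where $\nabla_\sigma^2$ is the covariant Hessian. Then
\[
\int_{S^2}F\,\Gamma_2(u)\,d\sigma\geq\frac{19}{4}\int_{S^2}F|\nabla_\sigma u|^2d\sigma.
\]
\end{prop}

Desvillettes et al.\ (2024) and Ji (2024) showed that the Fisher information becomes finite at positive times when the mass, energy, and entropy are finite. Lemma \ref{fisher} below is a local counterpart, and its main term is computed as in Guillen and Silvestre (2025). The bound of a weighted Fisher information by the entropy dissipation, which we use in Lemma \ref{nondeg}, goes back to Desvillettes (2015). Local entropy inequalities appear in Golse et al.\ (2024). The computation leading to \eqref{DV} is that of Desvillettes and Villani (2000) for Maxwell molecules.

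We also need the Cram\'er--Rao inequality and the logarithmic Sobolev inequality in the form of Stam (1959); see Carlen (1991).

\begin{prop}\label{LS}
Let $g$ be a smooth positive probability density on $\R^3$ whose coordinates have finite variances $\vartheta_j$, and suppose that $I_j=\int(\partial_jg)^2/g<\infty$ for $j=1,2,3$. Then $\vartheta_jI_j\geq1$ and
\[
\int g\log g\leq\frac32\log\frac{I_1+I_2+I_3}{6\pi e}.
\]
\end{prop}

\section{Proof of Theorem 1.1}

We write $B_R=\{|v|<R\}$, $A=A[f]$, $a=a[f]$, and $\xi=\nabla\log f$. The letters $C$ and $c$ stand for positive constants that may change from line to line. Note that $\dv_v(r^{-1}\Pi)=-2r^{-3}z$. If $f\leq K$ and $N(f)\leq N_0$, then
\begin{equation}\label{crude}
\int_{B_R}f\leq N_0R,\qquad \sup_{B_R}a\leq C(K,N_0)R^{2/3}\qquad(R\geq1).
\end{equation}
For the second bound, split the integral at $r=R^{1/3}$ and at $|v_*|=2R$.

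If a solution has $f_t\not\equiv0$, then $A$ is locally bounded and locally uniformly elliptic at nearby times. Hence $f_t>0$ everywhere, by the strong maximum principle.

A \emph{cutoff} is a function $\zeta\in C_c^\infty(\R^3)$ with $0\leq\zeta\leq1$. For positive $f$ define
\[
D_\zeta(f)=\frac12\iint ff_*\,r^{-1}|\Pi(\zeta\xi-\zeta_*\xi_*)|^2\,dv\,dv_*.
\]
The same expression with $\zeta\equiv1$ is the entropy dissipation $D(f)\in[0,\infty]$.

\begin{lem}\label{local}
Let $f$ be a solution, $\zeta$ a cutoff, $\kappa=\|D^2\zeta\|_\infty$, and $g=\zeta^2f$. Then, with an absolute constant $C$,
\begin{equation}\label{mass}
\Big|\frac d{dt}\int g\Big|\leq C\kappa\int\zeta af,
\end{equation}
and, at times when $f_t>0$,
\begin{equation}\label{ent}
\frac d{dt}\int g\log g+\frac12D_\zeta(f)\leq C\kappa\int\zeta af(1+\log^2g).
\end{equation}
\end{lem}

\begin{proof}
Since $\zeta\geq0$, we have $|\nabla\zeta|^2\leq2\kappa\zeta$. Thus $\sqrt\zeta$ is Lipschitz and $|\zeta-\zeta_*|^2\leq C\kappa r^2(\zeta+\zeta_*)$. For $\phi\in C_c^\infty$,
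\[
\frac d{dt}\int\phi f=\iint ff_*\big(r^{-1}\Pi:D^2\phi-2r^{-3}z\cdot(\nabla\phi-\nabla\phi_*)\big).
\]
If $\phi=\zeta^2$, the parenthesis is at most $C\kappa(\zeta+\zeta_*)/r$ in absolute value. This gives \eqref{mass}.

Next put
\[
U=\zeta\xi-\zeta_*\xi_*,\quad h=2(\log g+2)\nabla\zeta,\quad
W=2(\zeta-\zeta_*)r^{-3}z-r^{-1}\Pi\nabla\zeta_*.
\]
Then $\nabla(\zeta^2(\log g+1))=\zeta(\zeta\xi+h)$. Integration by parts in $v_*$ gives $\zeta(A\xi-2\nabla a)=\int f_*(r^{-1}\Pi U+W)dv_*$. Therefore
\[
\frac d{dt}\int g\log g=-\iint ff_*(\zeta\xi+h)\cdot(r^{-1}\Pi U+W).
\]
The product of the two first terms contributes $-D_\zeta$, by symmetrization. We have $|h|^2\leq C\kappa\zeta(1+\log^2g)$ and $r^2|W|^2\leq C\kappa(\zeta+\zeta_*)$. So the two terms containing $h$ are bounded by $\frac12D_\zeta$ plus the right side of \eqref{ent}. The last term equals $\iint ff_*(\nabla\zeta\cdot W+\zeta\dv_vW)$. Here $\dv_vW=2r^{-3}z\cdot(\nabla\zeta+\nabla\zeta_*)$, and symmetrization turns $\zeta\dv_vW$ into $(\zeta-\zeta_*)r^{-3}z\cdot(\nabla\zeta+\nabla\zeta_*)$. Both this and $\nabla\zeta\cdot W$ are bounded by $C\kappa(\zeta+\zeta_*)/r$.
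\end{proof}

The next lemma controls the right sides by means of the mass lying outside the support of the cutoff.

\begin{lem}\label{hardy}
Let $\zeta$ be a cutoff and $\Omega$ a Borel set at positive distance from its support. Let $f$ be smooth and positive, with
\begin{equation}\label{source}
N(f)\leq N_0,\qquad N(f1_\Omega)\geq\mu>0.
\end{equation}
Then, for every line $l$ and every $\varepsilon>0$,
\[
\int\zeta af+\frac1\varepsilon\int_{\dist(v,l)\leq\varepsilon}\zeta f\leq C\Big(1+\sqrt{D_\zeta(f)/\mu}\Big),
\]
where $C$ depends only on $\zeta$, $\Omega$, and $N_0$.
\end{lem}

\begin{proof}
Let $\nu=N(f1_\Omega)$ and $A'=A[f1_\Omega]$. On the support of $\zeta$ we have $a[f1_\Omega]\geq c\nu$ and $|A'|+|\nabla A'|\leq C\nu$. As $\zeta$ vanishes on $\Omega$, we have $D_\zeta\geq\int\zeta^2f\,\xi\cdot A'\xi$. Let $\psi$ be smooth and convex with $|\nabla\psi|\leq1$. Integration by parts and the Schwarz inequality yield
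\begin{equation}\label{convex}
\int\zeta f\,A':D^2\psi\leq C\nu+\int\zeta f|A'\xi|\leq C\nu+C\sqrt{\nu D_\zeta}.
\end{equation}
If $D^2\psi(v)\geq b$ on some two-dimensional subspace, then $\Pi:D^2\psi(v)\geq b$ for all $z$, because that subspace shares a line with $z^\perp$. In that case $A':D^2\psi\geq c\nu b$ at $v$.

For $\psi=(\varepsilon^2+\dist(v,l)^2)^{1/2}$ we can take $b=\varepsilon^2\psi^{-3}$. This proves the bound for the second term. For $\psi=(\varepsilon^2+|v-v_0|^2)^{1/2}$ we can take $b=\psi^{-1}$. Letting $\varepsilon\downarrow0$, we get
\[
\int\zeta f\,|v-v_0|^{-1}dv\leq C\Big(1+\sqrt{D_\zeta/\mu}\Big)
\]
for all $v_0$. For $v_0$ outside a fixed ball, this integral is at most $C/|v_0|$. Integration against $f(v_0)dv_0$ bounds the first term.
\end{proof}

\begin{lem}\label{short}
Let $\zeta$, $\Omega$ be as above, $0<\tau\leq\mu\leq1$, and $L=\log K\geq1$. Let $f\leq K$ be a solution satisfying \eqref{source} at all times in $[-\tau,0]$, and let $g=\zeta^2f$. Then $\int_{-\tau}^0D_\zeta(f_t)dt\leq CL^4$ and, for $-\tau\leq s\leq t\leq0$,
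\[
\Big|\int g_t-\int g_s\Big|\leq CL^2\sqrt{\tau/\mu},\qquad
\int g_t\log g_t-\int g_s\log g_s\leq CL^4\sqrt{\tau/\mu}.
\]
The constant depends only on $\zeta$, $\Omega$, and $N_0$.
\end{lem}

\begin{proof}
Where $g\geq K^{-2}$ we have $\log^2g\leq4L^2$. Elsewhere $\zeta f\log^2g\leq\sqrt{Kg}\log^2g\leq C$. The integral of $a$ over the support of $\zeta$ is at most $C$. By Lemma \ref{hardy}, the right side of \eqref{ent} is therefore at most
\[
CL^2\Big(1+\sqrt{D_\zeta/\mu}\Big)\leq\tfrac14D_\zeta+CL^4/\mu.
\]
Since $|\int g\log g|\leq CL$, the first assertion follows by integration in time. It implies $\int_{-\tau}^0(1+\sqrt{D_\zeta/\mu})\,dt\leq CL^2\sqrt{\tau/\mu}$. Now integrate \eqref{mass} and \eqref{ent} over $[s,t]$.
\end{proof}

In the next two lemmas $f\leq K$ is a solution on $(-1,0]$ such that
\begin{equation}\label{H}
N(f_0)\leq1,\qquad\int_{B_1}f_0\geq\mu,\qquad\int_{|v|\geq32}\frac{f_0}{|v|}\geq\mu,
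\end{equation}
where $0<\mu\leq1$. We assume $L=\log K\geq1$ and put $X=2L/\mu\geq2$. All constants in these lemmas are absolute, unless the contrary is stated.

\begin{lem}\label{nondeg}
There is a constant $p_0\geq1$ such that, with $\lambda=X^{-p_0}$,
\[
N(f_t)\leq C\quad\text{and}\quad\int_{B_2}\dist(v,l)^2f_t\,dv\geq\lambda
\]
for all $t\in[-\lambda,0]$ and all lines $l$.
\end{lem}

\begin{proof}
{\it Step 1} (condition \eqref{H} persists backward). Fix cutoffs $\zeta_0,\zeta_1,\zeta_2$ equal to $1$ on $B_1$, $B_8$, $\{1\leq|v|\leq2\}$ and supported in $B_2$, $B_9$, $\{1/2\leq|v|\leq4\}$, respectively. Let
\[
y_k(t)=\int\zeta_k^2f_t\quad(k=0,1),\qquad
y_k(t)=2^{-k}\int\zeta_2(2^{-k}v)^2f_t\quad(k\geq3),
\]
and $\Delta(t)=\sum_{k\neq2}|y_k(t)-y_k(0)|$. By \eqref{crude} and \eqref{mass}, $y_k'=O(2^{-4k/3})$ on compact time intervals, with a constant depending on $f$. Hence $\Delta$ is continuous. Whenever $\Delta(t)\leq\mu/2$, we have
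\begin{gather*}
N(f_t)\leq\sum_{k\neq2}y_k(t)\leq C,\qquad\int_{B_2}f_t\geq y_0(t)\geq\mu/2,\\
\int_{|v|\geq16}\frac{f_t}{|v|}\geq c\sum_{k\geq5}y_k(t)\geq c\mu.
\end{gather*}

Let $\tau=c_0\mu^3L^{-8}$ with $c_0$ small, and suppose that $\Delta\leq\mu/2$ on $[-\tau',0]$ for some $\tau'\leq\tau$. Lemma \ref{short} applies on this interval to $\zeta_0$ and $\zeta_1$, with $\Omega=\{|v|\geq16\}$ and $c\mu$ in place of $\mu$. For $k\geq3$ we apply it to the solution $4^kf_{4^kt}(2^kv)$, with $\zeta_2$ and $\Omega=B_{1/4}$. This rescaling does not increase $N$, and it replaces $\tau',\mu,K$ by $4^{-k}\tau'$, $2^{-k-1}\mu$, $4^kK$. We obtain
\[
\Delta(t)\leq C\sum_k(L+k)^22^{-k/2}\sqrt{\tau/\mu}\leq\mu/4\qquad(-\tau'\leq t\leq0).
\]
By continuity, $\Delta\leq\mu/2$ on all of $[-\tau,0]$.

{\it Step 2} (a time of moderate entropy). From now on let $\zeta=\zeta_0$, $g=\zeta^2f$, and $\bar y=y_0(0)$. Then $\mu\leq\bar y\leq2$ and $\bar y/2\leq\int g_t\leq2\bar y$ on $[-\tau,0]$. By Lemma \ref{short} there is $s\in[-\tau,-\tau/2]$ with $D_\zeta(f_s)\leq X^C$. By Lemma \ref{hardy}, a tube of radius $X^{-C}$ about any line carries at most $\mu/4$ of the mass of $g_s$, for a suitable $C$. Hence
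\[
\int_{B_2}|z\times e|^2f_s(v_*)dv_*\geq X^{-C}|e|^2\qquad(v,e\in\R^3).
\]
Restrict the integral defining $D_\zeta(f_s)$ to $B_2\times B_2$, where $r\leq4$, and expand the square. At time $s$ we get
\[
64D_\zeta\geq\iint_{B_2\times B_2}ff_*\zeta^2|z\times\xi|^2-\iint\zeta\zeta_*(z\times\nabla f)\cdot(z\times\nabla f_*).
\]
The last integral is bounded by $C$ after integration by parts in both variables. Thus $\int|\nabla\sqrt{g_s}|^2\leq X^C$, and $\int g_s^3\leq X^C$ by the Sobolev inequality. Jensen's inequality gives
\[
\int g_s\log g_s\leq\frac{y_0(s)}2\log\Big(\frac1{y_0(s)}\int g_s^3\Big)\leq C\bar y\log X.
\]

{\it Step 3} (later times). Let $t\in[s,0]$. By Lemma \ref{short} and the choice of $\tau$, we still have $\int g_t\log g_t\leq C\bar y\log X$. Let $m_1$ and $m_2$ be the masses of $g_t$ inside and outside a tube of radius $\varepsilon<1$. The tube meets $B_2$ in volume at most $C\varepsilon^2$. So, again by Jensen's inequality,
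\[
\int g_t\log g_t\geq m_1\log\frac{m_1}{C\varepsilon^2}+m_2\log\frac{m_2}C\geq2m_1\log\frac1\varepsilon-C\bar y\log X.
\]
For $\varepsilon=X^{-C'}$ with $C'$ large, this forces $m_1\leq\bar y/4$ and hence $m_2\geq\mu/4$. Choose $p_0$ so that $X^{-p_0}\leq\min(\tau/2,\varepsilon^2\mu/4)$.
\end{proof}

We now reach the property of a single range announced in Section 1.

\begin{lem}\label{fisher}
There is a constant $p$ such that \eqref{H} implies
\[
\int_{B_s}f_0\leq X^ps^2\qquad(0<s\leq1/2).
\]
\end{lem}

\begin{proof}
We work at a time in $[-\lambda,0]$, with $\lambda$ from Lemma \ref{nondeg}. Let $\rho(v)=(1-|v|^2)_+$ and $w=\rho^{40}$. Let $\eta=c_1\lambda$, with $c_1$ small, and $M=(\eta\rho)^{-1}$. Define
\begin{gather*}
\mathcal I=\int wf|\xi|^2,\qquad\mathcal G=\int wf(|\nabla\xi|^2+|\xi|^4),\\
\mathcal E=\int wM^7f\,(1+|\xi|)(1+|\xi|^2+|\nabla\xi|).
\end{gather*}
Our aim is the inequality
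\begin{equation}\label{ode}
\frac{d\mathcal I}{dt}\leq-c\lambda\,\mathcal I^2+C\lambda^{-31}.
\end{equation}
We have $d\mathcal I/dt=\delta\mathcal I[\partial_tf]$, where $\delta\mathcal I[h]=\int w(2\xi\cdot\nabla h-|\xi|^2h)$.

Two consequences of integration by parts will be used. First, from $\int wf|\xi|^4=-\int f\dv(w|\xi|^2\xi)$ and Young's inequality,
\begin{equation}\label{quartic}
\mathcal G\leq C\int wf|\nabla\xi|^2+C.
\end{equation}
Second, in any dimension, if $F>0$, $q=\partial_i\log F$, and $h=\dv(FV)$, then for a weight $\omega$
\begin{equation}\label{transport}
\int\omega(2q\,\partial_ih-q^2h)=-\int F\big(q^2V\cdot\nabla\omega+2\,\partial_iV\cdot\nabla(\omega q)\big).
\end{equation}
The high power of $\rho$ in $w$ removes all boundary terms on $\partial B_1$ below.

{\it Step 1} (splitting). Let $y=(v+v_*)/2$. Take a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\chi_0(r/(\eta\rho(y)^2))$ if $y\in B_1$, and $\chi=0$ otherwise. On the set
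\[
\mathcal N=\{(v,v_*)\colon y\in B_1,\ r\leq4\eta\rho(y)^2\}
\]
the numbers $\rho(v)$, $\rho(v_*)$, $\rho(y)$ are comparable. We have $|\nabla^j\chi|\leq Cr^{-j}$ for $j=1,2$. If $v\in B_1$ and $\chi\neq1$, then $r\geq c\eta\rho(v)^2\geq cM^{-2}$.

On $B_1$ write $A\nabla f-2f\nabla a=J_1+J_2$, where
\begin{gather*}
J_1=\int\chi^2r^{-1}\Pi(\xi-\xi_*)ff_*\,dv_*,\qquad J_2=f(\bar A\xi-\bar b),\\
\bar A=\int(1-\chi^2)r^{-1}\Pi f_*\,dv_*,\qquad
\bar b=-\int\dv_{v_*}\big((1-\chi^2)r^{-1}\Pi\big)f_*\,dv_*.
\end{gather*}
The coefficients $\bar A$, $\bar b$ and their first derivatives are bounded by $CM^6$. Since $\chi=0$ for $r\geq2\eta$, Lemma \ref{nondeg} gives $\bar A\geq3^{-3}(\lambda-C\eta^2)\geq c\lambda$ on $B_1$. Apply \eqref{transport} with $F=f$, $\omega=w$, and $V=\bar A\xi-\bar b$, sum over $i$, and use \eqref{quartic}. The result is
\begin{equation}\label{far}
\delta\mathcal I[\dv J_2]\leq-c\lambda\mathcal G+C\mathcal E+C.
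\end{equation}

{\it Step 2} (the main part of $J_1$). On $\R^6$ let $F=ff_*$ and $u=\log F$, and use the coordinates $y$, $r$, $\sigma=z/r$. Put
\[
\theta=2\chi r^{-3/2},\qquad Y=\theta\nabla_\sigma u\in\R^3,\qquad
V=\chi r^{-1/2}(Y,-Y),\qquad Z=|\nabla Y|+|Y|/r.
\]
As $\theta$ does not depend on $\sigma$, we have
\[
\dv J_1=\int h\,dv_*,\qquad h=\dv_{v,v_*}(FV)=\theta^2\Delta_\sigma F.
\]
The function $u$ is smooth and even in $z$. Hence, near $r=0$, $V$ is bounded, $\nabla V$ and $h$ are $O(r^{-1})$, and $\nabla h=O(r^{-2})$. So the diagonal produces no boundary terms, and
\begin{equation}\label{near}
\delta\mathcal I[\dv J_1]=\iint w(v)(2\xi\cdot\nabla_vh-|\xi|^2h)=S_1+S_2,
\end{equation}
where $S_1$ has the weight $w(y)$ and $S_2$ has the weight $\omega=w(v)-w(y)$.

Symmetrize $S_1$ in $v$ and $v_*$. We have
\[
\tfrac12(\nabla_vu\cdot\nabla_vh+\nabla_{v_*}u\cdot\nabla_{v_*}h)=\sum_e(eu)(eh)+r^{-2}\nabla_\sigma u\cdot\nabla_\sigma h,
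\]
where $e$ runs over $\partial_r$ and $\frac12\partial_{y_j}$, $j=1,2,3$. These four derivatives commute with $\Delta_\sigma$. Integration by parts on $S^2$ and Bochner's formula give
\begin{align*}
\int_{S^2}\big(2(eu)(eh)-(eu)^2h\big)&=-2\int_{S^2}F\big(|eY|^2-(e\theta)^2|\nabla_\sigma u|^2\big),\\
\int_{S^2}\big(2\nabla_\sigma u\cdot\nabla_\sigma h-|\nabla_\sigma u|^2h\big)&=-2\theta^2\int_{S^2}F\,\Gamma_2(u).
\end{align*}
Since $(3/2)^2<3$, we have $\sum_e(e\theta)^2\leq3\theta^2r^{-2}+Cr^{-3}|\nabla\chi|^2$. Proposition \ref{GS} applies on each sphere, because $F$ is even in $\sigma$. Thus
\begin{align*}
S_1\leq{}&-2\iint w(y)F\Big(\sum_e|eY|^2+\frac7{19}\theta^2r^{-2}\Gamma_2(u)\Big)\\
&+C\iint w(y)Fr^{-3}|\nabla\chi|^2|\nabla_\sigma u|^2.
\end{align*}
For the $\R^3$-valued map $Y$ we have $|Y|^2\leq|\nabla_\sigma Y|^2=\theta^2\Gamma_2(u)$. Also $|\nabla_\sigma u|\leq r(|\xi|+|\xi_*|)$ and $r^{-1}|\nabla\chi|^2\leq CM^6$. Consequently
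\begin{equation}\label{S1}
S_1\leq-c_2\iint_{\mathcal N}wFZ^2+C\mathcal E
\end{equation}
with an absolute constant $c_2>0$.

{\it Step 3} (the error due to the weight). On $\mathcal N$,
\[
|\omega|\leq Cwr/\rho,\quad|\nabla\omega|\leq Cw/\rho,\quad|V|\leq Cr^{1/2}Z,\quad|\nabla V|\leq Cr^{-1/2}Z.
\]
Apply \eqref{transport} in $\R^6$ to the three coordinates of $v$. It gives
\[
S_2\leq C\iint_{\operatorname{supp}\chi}wFZ\rho^{-1}\Big(r^{1/2}(|\xi|^2+|\nabla\xi|)+r^{-1/2}|\xi|\Big).
\]
Since $r\leq C\eta\rho^2$ there, Young's inequality yields
\begin{equation}\label{S2}
S_2\leq c_2\iint_{\mathcal N}wFZ^2+C\eta\,\mathcal G+C\iint wF\tilde\chi\rho^{-2}r^{-1}|\xi|^2.
\end{equation}
Here $\tilde\chi$ is defined like $\chi$ with $2\eta$ in place of $\eta$; it vanishes outside $\mathcal N$. From $2/r=-\dv_{v_*}\sigma$ we get
\[
\int\tilde\chi f_*r^{-1}dv_*\leq C\int1_{\mathcal N}f_*(M^2+|\xi_*|)\,dv_*.
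\]
As $|\xi|^2|\xi_*|\leq|\xi|^3+|\xi_*|^3$, the last term of \eqref{S2} is at most $C\mathcal E$.

{\it Step 4} (conclusion). The constants in \eqref{far}--\eqref{S2} do not depend on $c_1$, provided that it is small. We can thus fix $c_1$ so that $d\mathcal I/dt\leq-c\lambda\mathcal G+C\mathcal E+C$. By Young's inequality,
\[
C\mathcal E\leq\tfrac12c\lambda\mathcal G+C\lambda^{-3}\int wM^{28}f\leq\tfrac12c\lambda\mathcal G+C\lambda^{-31}.
\]
Since $\mathcal I^2\leq C\mathcal G$, this proves \eqref{ode}. Integrating \eqref{ode} over $[-\lambda,0]$, we find $\mathcal I(0)\leq C\lambda^{-16}$, whatever the value of $\mathcal I(-\lambda)$. The Sobolev inequality for $\sqrt{f_0}$ gives $\|f_0\|_{L^3(B_{1/2})}\leq C\lambda^{-16}$. H\"older's inequality finishes the proof.
\end{proof}

\begin{lem}\label{tail}
If $\varphi\in\Ra_\infty(K)$, then $\int\varphi(1+|\log\varphi|)<\infty$.
\end{lem}

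\begin{proof}
We may assume that $\varphi\not\equiv0$, so that $\varphi>0$. Constants may now depend on $\varphi$ and $K$. Let
\[
m(R)=\int_{B_R}\varphi,\qquad\alpha(R)=\int_{|v|\geq R}\frac\varphi{|v|},\qquad\Lambda(R)=m(R)+R\alpha(R).
\]
Then $\Lambda(R)=\int\min(1,R/|v|)\varphi$ is increasing and concave, $\Lambda'=\alpha$, and $\Lambda(R)/R\to0$ as $R\to\infty$.

Let $R\geq2$. By \eqref{comm}, the function $\Lambda(R)^{-1}R^3\varphi(Rv)$ belongs to $\Ra(1,CR^3)$. It satisfies \eqref{H} with
\[
\mu=\min\big(m(R),R\alpha(32R)\big)/\Lambda(R).
\]
Lemma \ref{fisher} with $s=1/R$ gives $m(1)/\Lambda(R)\leq(C\mu^{-1}\log R)^pR^{-2}$. As $\Lambda(R)\leq R\Lambda(1)$, it follows that $\mu\leq R^{-\delta}$ for large $R$, where $\delta=1/(2p)$. So every large $R$ satisfies at least one of
\[
\text{(a)}\quad m(R)\leq R^{-\delta}\Lambda(R),\qquad\qquad
\text{(b)}\quad R\alpha(32R)\leq R^{-\delta}\Lambda(R).
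\]

The derivative of $\log(\Lambda(R)/R)$ is $-m(R)/(R\Lambda(R))$. If (a) held for all large $R$, then $\Lambda(R)/R$ would have a positive limit. Hence (b) holds for arbitrarily large $R$. If it holds at a large $R$, then $R'=32R$ satisfies $R'\alpha(R')\leq32R^{-\delta}\Lambda(R')$, so that $m(R')\geq\Lambda(R')/2$. Thus (a) fails at $R'$, and (b) holds there.

By induction, $R_j\alpha(R_j)\leq CR_j^{-\delta}\Lambda(R_j)$ along a sequence $R_j=32^jR$, $j\geq1$. Concavity gives
\[
\Lambda(R_{j+1})\leq\Lambda(R_j)+31R_j\alpha(R_j)\leq(1+CR_j^{-\delta})\Lambda(R_j).
\]
Therefore $\Lambda$ is bounded, and $m(R_{j+1})-m(R_j)\leq32R_j\alpha(R_j)\leq CR_j^{-\delta}$. This shows $\int(1+|v|^{\delta/2})\varphi<\infty$. Finally, $|\log\varphi|\leq C+|v|^{\delta/2}$ where $\varphi\geq\exp(-|v|^{\delta/2})$, and $\varphi|\log\varphi|\leq C\exp(-\frac12|v|^{\delta/2})$ elsewhere.
\end{proof}

The energy may still be infinite at this stage, so we use a truncation. Let $H(f)=\int f\log f$ and
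\[
\phi_R(v)=\frac{|v|^2}{(1+|v|^2/R^2)^{3/2}},\qquad E_R^u(f)=\int\phi_R(v-u)f\,dv\qquad(u\in\R^3).
\]

\begin{lem}\label{finite}
Let $f\leq1$ be a solution on an open-ended interval $(-t_0,0]$, with $\int f_0=1$ and $H(f_0)>-\infty$. For $t\in(-t_0,0]$ we have $\int f_t=1$ and
\begin{equation}\label{Hthm}
H(f_0)+\frac12\int_t^0D(f_s)ds\leq H(f_t)\leq0.
\end{equation}
Further, with $S(t,R)=R^{-3/2}\int_t^0\sqrt{D(f_s)}\,ds$,
\begin{equation}\label{move}
\Big|\int\psi(v/R)(f_t-f_0)\Big|\leq C_\psi S(t,R),\qquad
\Big|\log\frac{E_R^u(f_t)}{E_R^u(f_0)}\Big|\leq CS(t,R)
\end{equation}
for all $\psi\in C_c^\infty$, $R>0$, and $u\in\R^3$, where $C$ is absolute.
\end{lem}

\begin{proof}
Use Lemma \ref{local} with $\zeta=\zeta_0(v/R)$, so that $\kappa=CR^{-2}$, and let $R\to\infty$. By \eqref{crude}, the right side of \eqref{mass} is $O(R^{-1/3})$ uniformly on $[t,0]$. Hence the mass is constant, and $f$ is positive. Distinguishing whether $g\geq R^{-8}$ or not, we get $\zeta f\log^2g\leq64f\log^2R+CR^{-2}$. So the right side of \eqref{ent} is $O(R^{-1/3}\log^2R)$. Since $f\leq1$ and the mass is finite, $\int g_s\log g_s\to H(f_s)\in[-\infty,0]$ for each $s$. Fatou's lemma now gives \eqref{Hthm}.

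For $\phi\in C_c^\infty$, at times when $D(f)<\infty$,
\[
\frac d{dt}\int\phi f=-\frac12\iint ff_*r^{-1}\Pi(\nabla\phi-\nabla\phi_*)\cdot(\xi-\xi_*).
\]
Indeed, $A\xi-2\nabla a$ is the locally uniform limit of $\int\zeta_0(v_*/R)f_*r^{-1}\Pi(\xi-\xi_*)dv_*$, and the Schwarz inequality justifies dominated convergence. Hence
\begin{equation}\label{CS}
\Big|\frac d{dt}\int\phi f\Big|^2\leq D(f)\iint ff_*r^{-1}|\Pi(\nabla\phi-\nabla\phi_*)|^2.
\end{equation}
As $r^{-1}|\nabla\phi-\nabla\phi_*|^2\leq2\|\nabla\phi\|_\infty\|D^2\phi\|_\infty$, the first bound in \eqref{move} follows. By approximation in the $C^2$ norm, \eqref{CS} extends to $\phi=\phi_R(\cdot-u)$ for almost every time. For the second bound it thus suffices to show
\begin{equation}\label{kernel}
r^{-1}|\Pi(\nabla\phi_R(v)-\nabla\phi_R(v_*))|^2\leq CR^{-3}\phi_R(v)\phi_R(v_*).
\end{equation}

We may assume $R=1$ and $|v_*|\leq|v|$. Write $\phi_1(v)=\Phi(|v|^2)$, $b=\max(1,|v_*|)$, and $d=\Phi'(|v|^2)-\Phi'(|v_*|^2)$. Since $\Pi v=\Pi v_*$, the left side of \eqref{kernel} is at most $4d^2|v_*|^2/r$. If $|v|\leq2b$, then $|d|\leq Cb^{-5}r|v|$ and $r\leq3b$, which gives the bound $Cb^{-9}|v|^2|v_*|^2$. If $|v|>2b$, then $|d|\leq Cb^{-3}$ and $r\geq|v|/2$, which gives $Cb^{-6}|v_*|^2/|v|$. In both cases \eqref{kernel} holds.
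\end{proof}

\noindent{\it Proof of Theorem \ref{main}}. Maxwellians are stationary, so those bounded by $K$ lie in $\Ra_\infty(K)$. Conversely, let $\varphi\in\Ra_\infty(K)$ and $\varphi\not\equiv0$. By Lemma \ref{tail} and \eqref{comm} we may assume $K=1$ and $\int\varphi=1$. Put $C_0=2|H(\varphi)|<\infty$.

{\it Step 1} (choice of a scale and a time). The positive continuous function $R^{-2}E_R^0(\varphi)$ tends to $0$ as $R\to\infty$. Hence there are arbitrarily large $R$ such that
\begin{equation}\label{record}
E^0_{kR}(\varphi)\leq k^2E_R^0(\varphi)\qquad\text{for all }k\geq1.
\end{equation}
Given an integer $n\geq2$, choose such numbers $R_0\geq n$ and $R_j\geq nR_{j-1}$, $j=1,\ldots,n$. Choose a solution $f\leq1$ on $(-R_n^3-1,0]$ with $f_0=\varphi$. By \eqref{Hthm} its total dissipation is at most $C_0$. So the dissipation on one of the intervals $[-R_j^3,-R_{j-1}^3]$ is at most $C_0/n$. With $R=R_j$, that interval contains a time $t$ such that
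\begin{equation}\label{good}
R^3D(f_t)\leq2C_0/n,\qquad S(t,R)\leq2\sqrt{C_0/n}.
\end{equation}
All these objects depend on $n$, and limits below are taken as $n\to\infty$. By \eqref{move}, the law of $v/R$ under $f_t$ converges to the point mass at $0$.

{\it Step 2} (entropy). Let $k=n^{1/7}$, $\gamma(v)=\exp(-|v|^2/(k^2R)^2)$, and $m=\int\gamma f_t$. Then $m\to1$ and $\int f_t\gamma\log\gamma\to0$. Put $g=\gamma f_t/m$. Since $f_t\leq1$,
\begin{equation}\label{Hg}
H(\varphi)\leq H(f_t)\leq\int\gamma f_t\log f_t=mH(g)+o(1).
\end{equation}
Let $\xi'=\nabla\log g$. Because $\gamma$ is Gaussian, $z\times(\xi'-\xi'_*)=z\times(\xi-\xi_*)$. Also $r^3\gamma\gamma_*\leq Ck^6R^3$. Hence, by \eqref{good},
\[
\mathcal D:=\frac12\iint gg_*|z\times(\xi'-\xi'_*)|^2\leq Ck^6R^3D(f_t)\to0.
\]
In particular $\int g|(v-v_*)\times\xi'|^2dv<\infty$ for almost every $v_*$. Taking three such points not on a line, we see that $\int g|\xi'|^2<\infty$. As $g$ has all moments, we may expand the square in $\mathcal D$ and integrate by parts. This gives $\iint(z\times\nabla g)\cdot(z\times\nabla g_*)=6$.

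Let $u$ be the mean of $g$. Choose axes that diagonalize its covariance, and use the notation of Proposition \ref{LS}. Then
\begin{equation}\label{DV}
\mathcal D=\int g|(v-u)\times\xi'|^2+\sum_{i\neq j}\vartheta_iI_j-6.
\end{equation}
Since $\vartheta_iI_j+\vartheta_jI_i\geq\vartheta_i/\vartheta_j+\vartheta_j/\vartheta_i\geq2$, it follows that $\vartheta_i/\vartheta_j\to1$. With $\vartheta=(\vartheta_1+\vartheta_2+\vartheta_3)/3$ we then get $\vartheta(I_1+I_2+I_3)\to3$. Proposition \ref{LS} and \eqref{Hg} yield
\begin{equation}\label{Hfinal}
H(\varphi)\leq-\tfrac32\log(2\pi e\vartheta)+o(1).
\end{equation}
Thus $\vartheta$ is bounded. The law of $v/R$ under $g$ also converges to the point mass at $0$, so Chebyshev's inequality gives $u/R\to0$.

{\it Step 3} (energy). Let $E=E_R^u(\varphi)$, with $n$ so large that $|u|\leq R$. Then
\[
E\geq c\int_{B_1}|v-u|^2\varphi\geq c(1+|u|^2).
\]
Since $\phi_R(v)\leq C\phi_R(v-u)+2|u|^2$, we also have $E_R^0(\varphi)\leq CE$. Now split the integral $E_R^u(f_t)$ at $|v|=kR$. Inside, $\gamma\to1$ uniformly. Outside, $\phi_R(v-u)\leq CR^3/|v|\leq Ck^{-3}\phi_{kR}(v)$. By \eqref{move}, \eqref{good}, and \eqref{record},
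\begin{align*}
(1+o(1))E=E_R^u(f_t)&\leq3\vartheta(1+o(1))+Ck^{-3}E^0_{kR}(f_t)\\
&\leq3\vartheta(1+o(1))+Ck^{-1}E.
\end{align*}
Hence $E\leq3\vartheta+o(1)$. So $u$ is bounded and $\vartheta$ is bounded away from $0$. Along a subsequence, $u\to u_\infty$ and $\vartheta\to\vartheta_\infty>0$. Fatou's lemma and \eqref{Hfinal} give
\[
\int|v-u_\infty|^2\varphi\leq3\vartheta_\infty,\qquad H(\varphi)\leq-\tfrac32\log(2\pi e\vartheta_\infty).
\]
Consequently the relative entropy of $\varphi$ with respect to the Gaussian density with mean $u_\infty$ and covariance $\vartheta_\infty I$ is at most $0$. Hence $\varphi$ is that density. This proves (i).

If $f\leq K$ is an ancient solution, then every $f_t$ lies in $\Ra_\infty(K)$ and is a Maxwellian by (i). The right side of \eqref{LC} therefore vanishes, which proves (ii). \qed

\section{Some examples}

\begin{ex}
No single range $\Ra(n,K)$ equals the limit class. Take a smooth, positive, rapidly decaying initial value that is not a Maxwellian, and its solution from Guillen and Silvestre (2025). At a small time $t>0$ the value $\varphi$ of this solution is still not a Maxwellian, and $\varphi\in\Ra(t,K')$ for some $K'$. By \eqref{comm}, $P_c\varphi\in\Ra(n,K)$ for all small $c>0$.
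\end{ex}

\begin{ex}
Suppose that $f_t(v)=|t|^{-1}G(|t|^{-b}v)$ satisfies \eqref{LC} for $t<0$, where $b\in\R$ and $G\geq0$ is smooth and bounded with $N(G)<\infty$. Then $G=0$. Indeed, $f_{t-1}$ is an ancient solution and tends uniformly to $0$ as $t\to-\infty$. Self-similar singularities were excluded by Bedrossian et al.\ (2022), also in the inhomogeneous setting, under decay assumptions on the profile. Here the profile need not be integrable.
\end{ex}

\begin{ex}
One power law survives if a singular point is allowed. For radial $f$ and $s=|v|$, the radial component of $A\nabla f-2f\nabla a$ is
\[
\frac{8\pi}3\Big(s^{-3}\int_0^sx^4f(x)dx+\int_s^\infty xf(x)dx\Big)f'(s)+8\pi s^{-2}f(s)\int_0^sx^2f(x)dx.
\]
For $f=|v|^{-k}$ with $2<k<3$ this equals
\[
8\pi s^{1-2k}\Big(\frac1{3-k}-\frac k{(5-k)(k-2)}\Big),
\]
which vanishes exactly for $k=5/2$. Thus $|v|^{-5/2}$, the power law of index $\beta=-1/2$, is stationary on $\R^3\setminus\{0\}$ and has $N(f)<\infty$. This solution is known in plasma physics; see Karas' et al.\ (1976). Its mass in $B_s$ is of order $s^{1/2}$. So Lemmas \ref{fisher} and \ref{tail} do not extend to solutions with an isolated singularity.
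\end{ex}

\section{Concluding remarks}

Theorem \ref{main} assumes one bound $K$ for the whole past. We have not determined the larger class $\bigcap_n\bigcup_K\Ra(n,K)$. Nor do we treat ancient solutions of equations in which $A[f]$ is modified by an additional matrix, as can happen in a blow-up limit (see Silvestre (2022)).

For the Landau equation with the kernel $r^{2+\gamma}\Pi$, $-3<\gamma<0$, and for the Boltzmann equation with soft potentials, one may likewise ask for the limit of the ranges when the mass is allowed to be infinite. The commutation \eqref{comm} has an analogue for these equations. Lemmas \ref{hardy} and \ref{fisher} use the particular form of the Coulomb kernel and would have to be reworked.

\begin{thebibliography}{16}

\bibitem{BGS} J. Bedrossian, M.\,P. Gualdani and S. Snelson. Non-existence of some approximately self-similar singularities for the Landau, Vlasov--Poisson--Landau, and Boltzmann equations. \emph{Trans.\ Amer.\ Math.\ Soc.} {\bf 375}, 2187--2216 (2022).

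\bibitem{BC} A.\,V. Bobylev and C. Cercignani. Self-similar solutions of the Boltzmann equation and their applications. \emph{J. Stat.\ Phys.} {\bf 106}, 1039--1071 (2002).

\bibitem{C} E.\,A. Carlen. Superadditivity of Fisher's information and logarithmic Sobolev inequalities. \emph{J. Funct.\ Anal.} {\bf 101}, 194--211 (1991).

\bibitem{CDH} K. Carrapatoso, L. Desvillettes and L. He. Estimates for the large time behavior of the Landau equation in the Coulomb case. \emph{Arch.\ Ration.\ Mech.\ Anal.} {\bf 224}, 381--420 (2017).

\bibitem{D} L. Desvillettes. Entropy dissipation estimates for the Landau equation in the Coulomb case and applications. \emph{J. Funct.\ Anal.} {\bf 269}, 1359--1403 (2015).

\bibitem{DGGL} L. Desvillettes, W. Golding, M.\,P. Gualdani and A. Loher. Production of the Fisher information for the Landau--Coulomb equation with $L^1$ initial data (2024). Preprint.

\bibitem{DVi} L. Desvillettes and C. Villani. On the spatially homogeneous Landau equation for hard potentials, II: $H$-theorem and applications. \emph{Comm.\ Partial Differential Equations} {\bf 25}, 261--298 (2000).

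\bibitem{GIJV} F. Golse, C. Imbert, S. Ji and A.\,F. Vasseur. Local regularity for the space-homogeneous Landau equation with very soft potentials. \emph{J. Evol.\ Equ.} {\bf 24} (2024).

\bibitem{GSi} N. Guillen and L. Silvestre. The Landau equation does not blow up. \emph{Acta Math.} {\bf 234}, 315--375 (2025).

\bibitem{J} S. Ji. Dissipation estimates of the Fisher information for the Landau equation (2024). Preprint.

\bibitem{KMN} V.\,I. Karas', S.\,S. Moiseev and V.\,E. Novikov. Nonequilibrium stationary distributions of particles in a solid body plasma. \emph{Sov.\ Phys.\ JETP} {\bf 44} (1976).

\bibitem{LM} X. Lu and C. Mouhot. On measure solutions of the Boltzmann equation, part II: Rate of convergence to equilibrium. \emph{J. Differential Equations} {\bf 258}, 3742--3810 (2015).

\bibitem{Sa} K. Sato. Description of limits of ranges of iterations of stochastic integral mappings of infinitely divisible distributions. \emph{ALEA Lat.\ Am.\ J. Probab.\ Math.\ Stat.} {\bf 8}, 1--17 (2011). arXiv:1012.0093.

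\bibitem{Si} L. Silvestre. Regularity estimates and open problems in kinetic equations (2022). arXiv:2204.06401.

\bibitem{St} A.\,J. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control} {\bf 2}, 101--112 (1959).

\bibitem{V} C. Villani. A review of mathematical topics in collisional kinetic theory. In: \emph{Handbook of Mathematical Fluid Dynamics}, Vol.\ I, North-Holland, pp.\,71--305 (2002).

\end{thebibliography}
\end{document}
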